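\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{question}[lemma]{Question}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\newtheorem{corollarya}[theorema]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\ex}{\operatorname{ex}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\U}{\mathcal U}

\begin{document}
\title{Precise Asymptotics for Definable Sets in Hyperbolic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
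Let $G$ be a torsion-free non-elementary hyperbolic group with entropy $h$. We prove that every first-order definable subset of $G^n$ either grows subexponentially or has $(c+o(1))L^{m-1}e^{hL/k}$ elements of length at most $L$, for integers $k$ and $m$ that do not depend on the metric. For the fundamental group of a closed negatively curved manifold, $c$ is a constant, which we identify with a volume. For a word metric it is a uniform limit of periodic functions of $L$. We prove a corresponding formula for closed geodesics, and deduce a limit law for first-order properties and an asymptotic count for the image of every word map.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A closed negatively curved manifold of entropy $h$ has asymptotically $e^{hL}/hL$ closed geodesics of length at most $L$ \cite{Mar}. On a hyperbolic manifold, prescribing the homology class costs only a power of $L$ \cite{KS,PS}. Finer algebraic conditions can change the exponential rate itself.

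\begin{theorem}[\cite{ES}]\label{thm:ES}
On a closed oriented hyperbolic surface $\Sigma$, the number of closed geodesics of commutator length $n$ and length at most $L$ is asymptotic to
\[\frac{2}{12^n\,n!\,(3n-2)!\,\vol(T^1\Sigma)^{2n-1}}\,L^{6n-4}e^{L/2}.\]
\end{theorem}

Chakraborty, Choi and Nag found the order of growth in all hyperbolic groups.

\begin{theorem}[\cite{CCN}]\label{thm:CCN}
In a non-elementary hyperbolic group with a word metric, the elements of commutator length $n$ have growth $\asymp L^{6n-2}e^{hL/2}$, and their conjugacy classes have growth $\asymp L^{6n-4}e^{hL/2}$. With squares in place of commutators, the powers of $L$ are $3n-2$ and $3n-4$.
\end{theorem}

They also compute the leading constants for free groups, and ask whether precise asymptotics exist for other groups and actions. Their proofs rest on Wicks forms, which are special to quadratic equations.

Having commutator length $n$ is one example of a first-order condition. A set $D\subset G^n$ is \emph{definable} if it is cut out by a first-order formula in the language of groups, with constants from $G$. Solution sets of equations and inequations are definable. So are their projections, such as images of word maps, and all sets obtained from these by further complements and projections. Bestvina and Feighn announced that a definable subset of a free group is negligible or has negligible complement. Kharlampovich and Myasnikov proved this, and gave a version for torsion-free hyperbolic groups \cite{KM}. Solution sets have also been described as formal languages \cite{CE}. These results leave open how large a negligible definable set is.

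\begin{question}\label{q}
Does the counting function of an arbitrary definable set have an asymptotic formula? If so, what determines its exponents and its leading constant?
\end{question}

\subsection{Main results}
We answer Question~\ref{q} for all definable sets of exponential growth. Throughout, $G$ is a torsion-free non-elementary hyperbolic group acting on a pointed space $(X,o)$ of one of two kinds.
\begin{itemize}
\item[(C)] $X$ is a proper CAT$(-1)$ space, the action is proper, cocompact and isometric, and the translation lengths generate a dense subgroup of $\mathbb R$. After rescaling, this includes the universal cover of every closed negatively curved manifold.
\item[(W)] $X$ is the Cayley graph of a finite generating set, $o=1$, and $L$ runs over the integers.
\end{itemize}
Put $|g|=d(o,go)$, and let $|g|=\sum|g_i|$ for a tuple. Let $B(L)$ be the set of tuples of a given size with $|g|\le L$, and let $h$ be the exponential growth rate of $G$.

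Write $G[y]=G*F(y_1,\dots,y_p)$. A \emph{pattern} in $p$ variables is an $n$-tuple $u$ of reduced words in $G[y]$ that involves every variable. The \emph{degree} of $y_i$ is the number of occurrences of $y_i^{\pm1}$ in $u$. The pattern is \emph{admissible} for $D\subset G^n$ if $u(z)\in D$ for a set of $z\in G^p$ whose density in $B(L)$ tends to one. A letter $y_i^{\pm1}$ \emph{has a successor} if all its occurrences in $u_1^{\pm1},\dots,u_n^{\pm1}$ are followed by the same coefficient and then by the same letter. A \emph{$k$-frame} is an admissible pattern in which every variable has degree $k$ and no letter has a successor. Frames take the place of the pre-Wicks forms of \cite{CCN}. Define
\begin{align*}
k&=\text{the least degree of a variable in an admissible pattern,}\\
m&=\text{the supremum of the number of variables in a $k$-frame,}
\end{align*}
with $k=\infty$ if no admissible pattern has a variable. Neither number depends on $X$ (Proposition~\ref{prop:01}).

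\begin{theorema}\label{A}
Let $D\subset G^n$ be definable. If $k=\infty$, then $|D\cap B(L)|\le e^{o(L)}$. Otherwise $1\le m<\infty$ and
\[|D\cap B(L)|=(c(L)+o(1))\,L^{m-1}e^{hL/k}.\]
\begin{enumerate}
\item In case \textup{(C)}, $c$ is the constant
\[c=\frac{\vol(D)}{h\,k^{m-1}(m-1)!},\]
where the volume $\vol(D)\in(0,\infty)$ is defined in Section~\ref{sec:vol}.
\item In case \textup{(W)}, $c$ is a uniform limit of periodic functions and is bounded away from zero. For a free group with a free basis it has period $k$.
\end{enumerate}
\end{theorema}

Now let $D\subset G$ be invariant under conjugation. Put $Y=X$ in case (C) and $Y=G$ in case (W), and let $l(g)=\min_{p\in Y}d(p,gp)$. Let $\mathcal C_D(L)$ be the set of conjugacy classes in $D$ with $l\le L$. For a manifold these are closed geodesics. A \emph{cyclic pattern} is a cyclically reduced word in $G[y]$ with at least one letter, read cyclically. Define $k$ and $m$ as before, using cyclic patterns and cyclic frames. Here $y^k$ is not a frame, since $y$ is its own successor. We set $m=0$ if there is no cyclic $k$-frame.

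\begin{theorema}\label{B}
Let $D\subset G$ be definable and invariant under conjugation. If $k=\infty$, then $|\mathcal C_D(L)|\le e^{o(L)}$. Otherwise $m<\infty$ and $|\mathcal C_D(L)|\asymp L^{m-1}e^{hL/k}$.

If $m\ge1$, the asymptotic formula of Theorem~\ref{A} holds for $|\mathcal C_D(L)|$, together with \textup{(1)} and \textup{(2)}. If $m=0$, then $|\mathcal C_D(L)|\sim k\,e^{hL/k}/hL$ in case \textup{(C)}.
\end{theorema}

For the sets in Theorem~\ref{thm:CCN}, that theorem identifies $k$ and $m$. So the questions of \cite{CCN} have positive answers in case (C). We record two consequences that go beyond quadratic equations.

\begin{corollarya}[Limit law]\label{C}
In case \textup{(C)}, let $D$ be a definable set of exponential growth. For every first-order property, the probability that a uniformly random element of $D\cap B(L)$ has that property converges as $L\to\infty$. The same holds for a random closed geodesic in a definable family of exponential growth.
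\end{corollarya}

\begin{corollarya}[Word maps]\label{D}
Let $w$ be a non-trivial element of a free group. Either every element of $G$ is a value of $w$, or for some $m\ge1$ the number of values in $B(L)$ is $(c(L)+o(1))L^{m-1}e^{hL/2}$, with $c$ as in Theorem~\ref{A}.
\end{corollarya}

\begin{remark}
Every pair $(k,m)$ of positive integers occurs in Theorem~\ref{A}: take a product of $m$ copies of the diagonal in $G^k$. In case (W) the coefficient need not be constant, since commutators in a free group have even length.

Torsion must be excluded. In $(F_2\times\mathbb Z/2)*\mathbb Z$ with its standard generators, $e^h=(5+\sqrt{33})/2$. The centralizer of the involution is definable and has growth rate $\log3$, which lies strictly between $h/2$ and $h$.

We do not determine the growth when $k=\infty$. In case (W) with $m=0$ we obtain only the order of growth.
\end{remark}

\subsection{Interpreting the leading constant as a volume}\label{sec:vol}
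Assume (C). By Roblin's equidistribution theorem \cite[Th\'eor\`eme 4.1.1]{Rob}, a suitable multiple $\nu$ of the Patterson--Sullivan measure at $o$ satisfies
\begin{equation}\label{eq:roblin}
he^{-ht}\sum_{g\in G,\ |g|\le t}\delta_{go}\otimes\delta_{g^{-1}o}\longrightarrow\nu\otimes\nu
\end{equation}
weakly as $t\to\infty$. The measure $\nu$ is conformal of dimension $h$ and has no atoms.

Let $\F$ be the set of $k$-frames in the variables $y_1,\dots,y_m$. For $u\in\F$, let the $2m$ points $z_i^{\pm1}o$ converge to $\xi\in(\partial X)^{2m}$. We shall see that for almost every $\xi$ there is a finite limit
\[b_u(\xi)=\lim\,(|u(z)|-k|z|).\]
Give $\F\times(\partial X)^{2m}$ the measure $\mu$ that equals $e^{-hb_u/k}\nu^{\otimes2m}$ on the copy indexed by $u$.

Let $\Gamma$ be the group of changes of variables $y_i\mapsto a_iy_{\pi(i)}^{\pm1}a_i'$, where $a_i,a_i'\in G$ and $\pi$ is a permutation. It acts by $\gamma(u,\xi)=(u\gamma^{-1},\gamma\xi)$. This action preserves $\mu$ and has a measurable fundamental domain, and $\vol(D)$ is the measure of such a domain. For conjugacy classes, use cyclic frames and $l(u(z))$. The resulting formula has the form that Batyrev--Manin and Peyre predict for rational points \cite{BM,Pey}.

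Here is a check, which is not used later. On a hyperbolic surface, a maximal Wicks form of genus $n$ is a cyclic $2$-frame with $6n-3$ variables. Its volume is a product over the $4n-2$ vertices of its graph, divided by the order of its automorphism group, and each vertex contributes $(8/\vol T^1\Sigma)^{1/2}$. Summing with the mass formula of \cite{BV} gives exactly the constant in Theorem~\ref{thm:ES}.

\subsection{Overview of proofs}
\subsubsection{Organization of the paper}
Section~\ref{sec:prelim} fixes notation and states the three results on equations and first-order theories that we use. Sections~\ref{sec:desc} and~\ref{sec:def} describe the definable sets of density zero, uniformly in families. Theorem~\ref{A} is proved in Sections~\ref{sec:upper}--\ref{sec:asym}, and Theorem~\ref{B} in Section~\ref{sec:conj}.

\subsubsection{Upper bounds}
The elements of a definable set of density zero have repeated subwords. We use the repetitions to refine a pattern until it becomes admissible. Applying the same procedure to the coefficients of a frame, we cover $D$ by a summable family of frames.

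\subsubsection{Lower bounds and asymptotics}
The pairs of substitutions that give the same element form another definable set. Its frames are easy to classify, so the upper bound controls multiplicities. Up to a small error, the count then depends only on the geometry near the ends of the substituted elements, and this geometry equidistributes. Equidistribution plays a similar role in \cite{ES}.

\section{Preliminaries}\label{sec:prelim}

Let triangles in $X$ be $\delta$-thin, and let every point of $X$ be within $\rho$ of $Go$. Fix a geodesic $[o,go]$ for each $g$. Implied constants never depend on $L$ or on the elements being counted. By \cite{Coo}, the ball of radius $L$ in $G$ has $\asymp e^{hL}$ elements. Hence, for $L\ge2$,
\begin{equation}\label{eq:growth}
|B(L)|\asymp L^{n-1}e^{hL}\ \text{ in }G^n,\qquad \sum_{g\in G,\ |g|\le L}e^{-h|g|}\lesssim L.
\end{equation}
A subset of $G^n$ is \emph{thin} if its density in $B(L)$ tends to zero, and \emph{generic} if its complement is thin. Changes of variables as in Section~\ref{sec:vol} alter lengths by a bounded amount, so they preserve thinness and admissibility. They also take frames to frames.

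\begin{definition}
A \emph{template} is a tuple of words $c_0\lambda_1c_1\cdots\lambda_rc_r$, with \emph{coefficients} $c_s\in G$ and \emph{letters} $\lambda_s\in\{y_i^{\pm1}\}$. It is a pattern when it contains no subword $\lambda\,1\,\lambda^{-1}$. Its \emph{shape} is obtained by forgetting the coefficients, and $\sigma(c)$ denotes the template with shape $\sigma$ and coefficient tuple $c$. For $u=\sigma(c)$ we put $\|u\|=|c|$. If $y_i$ has degree $d_i$, the \emph{excess} of the instance $u(z)$ is
\[\ex(u,z)=\|u\|+\sum d_i|z_i|-|u(z)|\ge0.\]
Its \emph{break points} are the values of the prefixes of $u_j$ that end just before or just after a letter, together with $1$ and $u_j(z)$.
\end{definition}

We allow templates without variables. Such a template is admissible, and is a frame, exactly when it belongs to $D$.

Suppose that the break point $p$ precedes $p'$ in the $j$th coordinate. The triangle inequality and hyperbolicity give
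\begin{equation}\label{eq:break}
|p'|\ge|p|+|p^{-1}p'|-\ex(u,z),\qquad d(po,[o,u_j(z)o])\le\ex(u,z)+2\delta.
\end{equation}
Call the instance \emph{$R$-aligned} if every break point is within $R$ of its geodesic, and $|p|\le|p'|+R$ whenever $p$ precedes $p'$. By \eqref{eq:break}, bounded excess implies alignment. Conversely, alignment gives $|p^{-1}p'|\le|p'|-|p|+6R$, so it bounds the excess in terms of $R$ and the shape.

\begin{lemma}\label{lem:subst}
Let $\ex(u,z)\le E$. Suppose that $z_J=v(z')$ for a set $J$ of variables, with $\ex(v,z')\le E'$, and put $d=\max_Jd_j$. Form $u'$ by substituting $v_j$ for $y_j$, $j\in J$, and multiplying adjacent coefficients. Then the new excess is at most $E+dE'$, and
\[\|u'\|\ge\|u\|+\sum_{j\in J}d_j\|v_j\|-E-dE'.\]
\end{lemma}
\begin{proof}
Before we multiply, the pieces have total length at most $|u(z)|+E+dE'$. Multiplying does not increase the total, and cannot bring it below $|u(z)|$.
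\end{proof}

Fix a finite generating set $S$ of $G$, independent of $X$. A word in $S^{\pm1}$ is \emph{$N$-quasigeodesic} if each subword with $r$ letters represents an element of $S$-length at least $r/N-N$. Free reduction preserves this property. By the Morse lemma, there is $C=C(N)$ with the following two properties.
\begin{itemize}
\item[(M1)] If such a word for $g$ is cut into subwords representing $g_1,\dots,g_r$, then $\sum|g_i|\le|g|+Cr$.
\item[(M2)] The subwords of all such words for $g$ represent at most $C(1+|g|)^2$ elements.
\end{itemize}

\begin{theorem}[Rips--Sela \cite{RS}; see also \cite{CE}]\label{thm:RS}
For every $t$ there is $N$ with the following property. Suppose that we are given a finite symmetric set $A\subset G$ and $t$ relations $g_1g_2g_3=1$ among its elements. Then there are $N$-quasigeodesic words $\tilde g$ representing the elements $g\in A$, compatible with inversion, such that each relation can be written in $F(S)$ as
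\[\tilde g_i=p_ic_ip_{i+1}^{-1}\qquad(i\bmod3).\]
Here each $c_i$ has at most $N$ letters, and $c_1c_2c_3=1$ in $G$.
\end{theorem}

The next theorem is the form of quantifier elimination \cite{Se7} given in \cite{KM}.

\begin{theorem}[{\cite[\S\S2, 6]{KM}}]\label{thm:QE}
Every definable subset of $G^n$ is a Boolean combination of sets
\[\{g:\exists Q\,\big(U(g,Q)=1\ \wedge\ \neg\exists Q'\ V(g,Q,Q')=1\big)\},\]
where $U$ and $V$ are finite systems of equations with coefficients in $G$.
\end{theorem}

\begin{theorem}[{Sela \cite[Theorems 5.1, 5.2]{Se8}}]\label{thm:stable}
The theory of $G$ is stable. In particular, for each definable family $(D_c)$ there is $q$ such that no set of size $q$ has all of its subsets cut out by members of the family.
\end{theorem}

\section{Descriptions of solutions}\label{sec:desc}

\begin{definition}
Let $w=(w_1,\dots,w_n)$ be a tuple of strings in the letters $x_1^{\pm1},\dots,x_N^{\pm1}$. Write the $2n$ strings $w_j^{\pm1}$ on disjoint intervals of integers, and partition the positions according to the letter they carry. A \emph{translation} is a map $i\mapsto i+t$ between two subintervals of these intervals. The \emph{complexity} of $w$ is the least number of translations that generate the partition.
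\end{definition}

For fixed $n$ and $N$, the number of tuples with complexity at most $N$ and at most $L$ letters is bounded by a polynomial in $L$. The first step of the next proof is a discrete analogue of Gaboriau's independent generators \cite{Gab}.

\begin{lemma}\label{lem:sub}
The complexity of a subtuple of $w$ is bounded in terms of $n$ and the complexity $b$ of $w$.
\end{lemma}
\begin{proof}
Concatenate the $2n$ intervals into one interval $I$, so that those of the subtuple form an initial interval $I_0=[1,n_0]$.

\emph{Step 1: removing redundant pairs.} View the positions as the oriented edges of a path. Go through the translations in turn, and through the pairs $(i,i+t)$ of each translation from left to right, identifying the two edges. Keep a pair if its edges are still distinct when we reach it.

The quotient graph is always connected. Unless a pair is the first of its translation, its two edges already have the same initial vertex. Such a pair, if kept, lowers the first Betti number by one when the terminal vertices already agree, and leaves it unchanged otherwise. A first pair raises it by at most one. So the Betti number drops at most $b$ times.

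Suppose that a kept pair $(e,e')$ is not first, and that the next pair $(f,f')$ of its translation is discarded. Just before $e$ and $e'$ are identified, either $f=f'$ or $\{f,f'\}=\{e,e'\}$. In both cases $f$ and $f'$ have the same initial vertex, so the terminal vertices of $e$ and $e'$ agree and the Betti number drops. Hence the kept pairs form at most $3b$ runs of consecutive pairs.

\emph{Step 2: a permutation.} The kept pairs are the edges of a forest on $I$ whose components are the classes of the partition. Multiplying by a transposition that joins two cycles merges them. So the product $\pi$ of the kept transpositions, in any order, has these classes as its cycles.

Call $i$ a \emph{break} of a permutation $\pi$ of $\mathbb Z$ if $\pi(i+1)\ne\pi(i)+1$. The number of breaks is subadditive under composition. Consider a run with $t>0$ and $i_1\le i\le i_2$; the case $t<0$ is symmetric. Its product, taken in order, sends $i$ to $i+t$ on $[i_1,i_2]$. It sends each other point of $[i_1+t,i_2+t]$ to the first point of $[i_1,i_2]$ in the same class modulo $t$. This permutation has at most four breaks, so $\pi$ has at most $12b$.

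\emph{Step 3: first return.} The cycles of the first return map $\pi_0$ of $\pi$ to $I_0$ are the classes of the restricted partition. For $i<n_0$ we have $\pi_0(i+1)=\pi_0(i)+1$, unless $\pi_0(i)=n_0$ or the orbit of $i$ meets a break before it returns. These orbit segments are disjoint for distinct $i$. So $\pi_0$ consists of at most $12b+2$ translations of $I_0$. Cutting them at the ends of the strings finishes the proof.
\end{proof}

\begin{definition}
An \emph{$N$-description} of a tuple $g$ consists of a tuple $w$ of strings in $x_1^{\pm1},\dots,x_N^{\pm1}$ of complexity at most $N$, and non-empty words $\omega_1,\dots,\omega_N$ in $S^{\pm1}$. We require each $w_j(\omega)$ to be an $N$-quasigeodesic word for $g_j$. The variable $x_t$ is \emph{free} if $\omega_t$ has at least two letters.

An \emph{$N$-core} of $g$ is a non-empty subtuple with an $N$-description in which no free variable occurs exactly once. Let $\T_N$ be the set of tuples that have an $N$-core. For a tuple $a$, let $\T_N(a)$ be the set of $g$ such that $(a,g)$ has an $N$-core containing a coordinate of $g$.
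\end{definition}

The next lemma is a form of Merzlyakov's theorem \cite{Mer}. The cutting argument goes back to Makanin \cite{Mak} and Plandowski--Rytter \cite{PR}. Variables that occur once are removed in a similar way in \cite{KM}.

\begin{lemma}\label{lem:formal}
For every finite system $U(P,Q)=1$ over $G$ there is $N$ with the following property. If $U(g,q)=1$ and $g\in G^n\setminus\T_N$, then there is a tuple $\phi$ in $G[y_1,\dots,y_n]$ with $U(y,\phi)=1$ and $\phi(g)=q$.
\end{lemma}
\begin{proof}
After adding unknowns, we may assume that each equation either fixes the value of an unknown or makes a product of three unknowns or their inverses trivial. Theorem~\ref{thm:RS} lifts the given solution to a solution of a system $\tilde U$ over $F(S)$, in which the $p_i$ are new unknowns and the $c_i$ are constants. Only finitely many systems $\tilde U$ arise. Any solution of $\tilde U$ in $F(S)*F(x)$ maps to a solution of $U$ in $G[x]$. Adding more unknowns, we may assume that every equation of $\tilde U$ has the form $A_1A_2A_3=1$, $A=1$, or $A=s$ with $s\in S^{\pm1}$.

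Write the reduced values of all unknowns, and their inverses, on disjoint intervals, with one edge for each letter. An equation $A_1A_2A_3=1$ means that $A_i=P_iP_{i+1}^{-1}$ without cancellation. It gives a label-preserving translation between the two copies of each $P_i^{\pm1}$. Call a vertex \emph{singular} if it is an end of an interval, or of the domain or range of a translation. Cut the intervals at all vertices that can be reached from singular vertices by translations and their inverses.

The translations carry the resulting pieces to pieces, so they sort the pieces into classes. Follow the left end of a piece along translations until it first reaches a singular vertex. The whole piece travels with it. So each class contains a piece that starts at a singular vertex, and the number of classes is bounded. Inversion acts on the classes. It fixes none, because a non-empty reduced word is not its own inverse. Name the classes $x_t^{\pm1}$, and let $\omega_t$ be the word spelled by $x_t$.

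Each unknown is now a string in the $x_t^{\pm1}$, and these strings satisfy the equations $A_1A_2A_3=1$ in $F(x)$. A variable that appears in an equation $A=s$ is not free. So the strings solve $U$ in $G[x]$ once the non-free variables are given their values. They have bounded complexity. By Lemma~\ref{lem:sub}, there is $N$ depending only on $U$ such that they give an $N$-description of every subtuple of $g$.

Let $w_1,\dots,w_n$ be the strings for $g$. No subtuple is a core, so we can repeatedly find a free variable that occurs exactly once among the remaining strings, and remove the string containing it. After renumbering, $x_i$ occurs once in $w_i$ and does not occur in $w_j$ for $j>i$. Give all other variables their values. The triangular system $w_i(x)=y_i$ can then be solved for $x_1,\dots,x_n$ in $G[y]$, and at $y=g$ its solution is the original value of $x$. Substituting into the strings for $Q$ gives $\phi$.
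\end{proof}

\begin{lemma}\label{lem:core}
For all $N,K,n,n'$ there is $N'$ with the following property. Let $a\in G^{n'}$ and $L\ge\max(|a|,2)$. There is a set $\mathcal P$ of pairs $(J,v)$, where $\emptyset\ne J\subset\{1,\dots,n\}$ and $v$ is a template, such that:
\begin{enumerate}
\item each $v$ has at most $N'$ letters, and all its degrees lie in $[2,K]$;
\item $\sum_{\mathcal P}e^{-h\|v\|/(K+1)}\le L^{N'}$;
\item for each $g\in G^n\cap\T_N(a)\cap B(L)$ there is $(J,v)\in\mathcal P$ such that $g_J$ is an instance of $v$ with excess at most $N'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a core of $(a,g)$ that meets $g$, and let $J$ index its coordinates in $g$. Its strings have $O(L)$ letters, so there are polynomially many possibilities for them. Sort the variables that occur in the strings for $g_J$ into three types.
\begin{itemize}
\item[(i)] Those that are not free or that also occur in a string for $a$. By (M2), they have polynomially many possible values in $G$.
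\item[(ii)] The other variables that occur more than $K$ times.
\item[(iii)] The rest, which occur between $2$ and $K$ times.
\end{itemize}
Substitute the values of types (i) and (ii), and multiply out. This gives a template $v$ satisfying (1), and the excess is bounded by (M1).

Now cut the coefficients of $v$ at $K+1$ occurrences of each variable of type (ii). If these variables have values $g'_t$, then (M1) gives $\|v\|\ge(K+1)\sum|g'_t|-O(1)$. Summing over the $g'_t$ with \eqref{eq:growth} proves (2).
\end{proof}

\begin{corollary}\label{cor:thin}
Each $\T_N(a)$ is thin. In $G$ itself, $|\T_N\cap B(L)|\le L^{O(1)}e^{hL/2}$. A non-trivial element of $G[y]$ vanishes only on a thin set.
\end{corollary}
\begin{proof}
Take $K=1$. Then $v$ has no variables, so the possible subtuples $g_J$ satisfy $\sum e^{-h|g_J|/2}\le L^{N'}$. This proves the second claim. By \eqref{eq:growth}, the tuples with some $|g_i|\le\sqrt L$ make up a vanishing proportion of $B(L)$. The other tuples in $\T_N(a)\cap B(L)$ number
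\[\lesssim L^ne^{hL}\sum_{|g_J|>\sqrt L}e^{-h|g_J|}\le L^{n+N'}e^{hL-h\sqrt L/2}.\]
The last claim is Lemma~\ref{lem:formal} with no unknowns $Q$.
\end{proof}

\section{Thin definable sets}\label{sec:def}

We begin with a variant of the dichotomy of \cite{KM}. The sets $\T_N$ do not depend on $X$, so it shows that admissibility does not either.

\begin{proposition}\label{prop:01}
For every definable $D\subset G^n$ there is $N$ such that $D$ or its complement lies in $\T_N$. In particular, $D$ is thin or generic.
\end{proposition}
\begin{proof}
The sets with this property form a Boolean algebra, so we may assume that $D$ has the form in Theorem~\ref{thm:QE}. Take $N$ from Lemma~\ref{lem:formal} for $U$, and suppose that some $g\in D$ lies outside $\T_N$. Its witness $Q$ equals $\phi(g)$ for some $\phi$ with $U(y,\phi)=1$.

Take $N'$ from the same lemma for the system $V(P,\phi(P),Q')=1$. If some $g'\notin\T_{N'}$ were outside $D$, this system would have a solution with $P=g'$. It would then have a solution in $G[y]$ with $P=y$, and hence one with $P=g$. That is impossible, since $\phi(g)$ is a witness for $g$.
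\end{proof}

\begin{lemma}\label{lem:fubini}
A definable subset of $G^{n'}\times G^n$ is generic if and only if its fibre over $a$ is generic for a generic set of $a\in G^{n'}$.
\end{lemma}
\begin{proof}
If a set lies in $\T_N$, then its fibre over any $a\notin\T_N$ lies in $\T_N(a)$. Apply this to the set or to its complement.
\end{proof}

The constant in Proposition~\ref{prop:01} depends on the coefficients of the formula. Stability removes this dependence, at the cost of boundedly many auxiliary elements.

\begin{proposition}\label{prop:uniform}
Let $(D_c)$ be a definable family of subsets of $G^n$.
\begin{enumerate}
\item The set of $c$ for which $D_c$ is generic is definable.
\item There are $q$ and $N$ such that, for every thin $D_c$ and every $L$, some tuple $a$ of fewer than $q$ elements of $D_c\cap B(L)$ satisfies $D_c\cap B(L)\subset\T_N(a)$.
\end{enumerate}
\end{proposition}
\begin{proof}
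Take $q$ from Theorem~\ref{thm:stable}. Let $\Theta$ be the definable set of $(a_1,\dots,a_{2q})\in(G^n)^{2q}$ such that some $D_c$ contains $a_1,\dots,a_q$ and none of the other $a_i$. If $\Theta$ were generic, all permutations of some tuple would lie in $\Theta$. Then every subset of $\{a_1,\dots,a_q\}$ would be cut out by the family. So $\Theta\subset\T_N$ for some $N$.

Let $A$ be whichever of $D_c$ and its complement is thin. We claim that $A^q\subset\T_N$. Let $a\in A^q$. The set $(G^n\setminus A)^q$ is generic, so it contains some $a'\notin\T_N(a)$. One of $(a,a')$ and $(a',a)$ lies in $\Theta$, and so has an $N$-core. This core does not meet $a'$, so $a\in\T_N$.

For (1), fix a tuple in $(G^n)^{2q-1}\setminus\T_N$. By the claim, fewer than $q$ of its entries lie in $A$. So $D_c$ is generic exactly when it contains at least $q$ of them.

For (2), choose a tuple $a$ of elements of $D_c\cap B(L)$ that has no $N$-core and has as many entries as possible. It may be empty, and by the claim it has fewer than $q$ entries. For each $g\in D_c\cap B(L)$, the tuple $(a,g)$ has an $N$-core, which must meet $g$.
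\end{proof}

\begin{remark}[Merging]\label{rem:merge}
Let $u$ be an admissible pattern with all degrees equal to $k$, in which $\lambda$ is always followed by $c\lambda'$. Then $\lambda'\ne\lambda$, because the words are finite. Also $\lambda'\ne\lambda^{-1}$. Otherwise $\lambda c\lambda^{-1}$ and its inverse would both occur, giving $c^2=1$ and hence $c=1$.

The letters $\lambda$ and $\lambda'$ each occur $k$ times in $u^{\pm1}$. So their variables occur only inside $(\lambda c\lambda')^{\pm1}$, and we may replace this subword by a new letter. The new pattern has all degrees equal to $k$, and the excess of an instance does not increase. It is admissible, since by Lemma~\ref{lem:fubini} we may fix a suitable value for $\lambda'$. Repeating the step gives a $k$-frame. Each of its letters stands for a subword of $u^{\pm1}$, which we call a \emph{block}.
\end{remark}

\section{Element count: Upper bounds}\label{sec:upper}

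\subsection{Covering by admissible patterns}

\begin{proposition}\label{prop:cover}
Let $D\subset G^n$ be definable, let $K\ge1$ and $R\ge0$, and put $\theta=h/(K+1)$. There is $N$ such that for each $L\ge2$ there is a set $\U_L$ of admissible patterns with the following properties.
\begin{enumerate}
\item Each $u\in\U_L$ has at most $N$ letters, and its degrees are at most $K$.
\item $\sum_{u\in\U_L}e^{-\theta\|u\|}\le L^N$.
\item Each $g\in D\cap B(L)$ equals $u(z)$ for some $u\in\U_L$, where $\ex(u,z)\le N$ and $|z_i|>\ex(u,z)+R$ for all $i$.
\end{enumerate}
\end{proposition}
\begin{proof}
We prove a relative statement. Fix a shape $\sigma$ and $E\ge0$. We claim that there is $N$ such that, for every template $u$ of shape $\sigma$, the conclusion holds for those $g$ that are instances of $u$ with excess at most $E$, with the bound $L^Ne^{-\theta\|u\|}$ in (2). The proposition is the case $u=(y_1,\dots,y_n)$, $E=0$.

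Let $n_j$ be the number of variables of $\sigma$ of degree $j$, and $n_\infty$ the number of degree greater than $K$. We use induction on $(n_1,\dots,n_K,n_\infty)$ in lexicographic order, which is a well-ordering. Let $g=u(z)\in D\cap B(L)$ with $\ex(u,z)\le E$, so that $|z|\le L+E$.

\emph{Case 1: some variable has $d_i>K$ or $|z_i|\le E+R$.} Substitute the value $z_i$ for $y_i$. This gives a template $u'$ of smaller shape, and the excess is still at most $E$. By Lemma~\ref{lem:subst}, $\|u'\|\ge\|u\|+d_i|z_i|-E$. So by \eqref{eq:growth} the templates that arise satisfy
\begin{equation}\label{eq:step}
\sum_{u'}e^{-\theta\|u'\|}\le L^{O(1)}e^{-\theta\|u\|}.
\end{equation}

If Case 1 does not apply, then $u$ is a pattern, because a subword $\lambda\,1\,\lambda^{-1}$ would contribute $2|z_i|>E$ to the excess.

\emph{Case 2: $u$ is admissible.} We put $u$ in $\U_L$.

\emph{Case 3: $u$ is not admissible.} The set $\{z:u(z)\in D\}$ is a thin member of a definable family that depends only on $\sigma$. Apply Proposition~\ref{prop:uniform}(2) at scale $L+E$, and then Lemma~\ref{lem:core}. We obtain a set $\mathcal P$, depending on $u$ and $L$, such that $z_J=v(z')$ with bounded excess for some $(J,v)\in\mathcal P$.

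Substitute $v$ into $u$ to get $u'$. By Lemma~\ref{lem:subst}, the excess stays bounded and $\|u'\|\ge\|u\|+\|v\|-O(1)$. So \eqref{eq:step} holds again. Let $d=\min_Jd_j$. We have removed a variable of degree $d\le K$ and none of lower degree, and each new variable has degree at least $2d$. So the shape of $u'$ is smaller.

In Cases 1 and 3 only finitely many new shapes arise, and all constants depend only on $\sigma$ and $E$. Applying the induction hypothesis to each $u'$ completes the proof.
\end{proof}

If $k=\infty$, the patterns in $\U_L$ have no variables. Then $|D\cap B(L)|\le L^Ne^{hL/(K+1)}$ for every $K$, which is the first assertion of Theorem~\ref{A}. If $k<\infty$, take $K=k$. All degrees then equal $k$, and \eqref{eq:growth} gives
\begin{equation}\label{eq:weak}
|D\cap B(L)|\le L^{O(1)}e^{hL/k}.
\end{equation}

\subsection{A summable family of frames}

\begin{proposition}\label{prop:sum}
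Let $D$ be definable. Suppose that every variable in an admissible pattern has degree at least $k$, and that every $k$-frame has at most $m$ variables. Then there are a constant $E$ and a set $\U$ of $k$-frames with
\[\sum_{u\in\U}e^{-h\|u\|/k}<\infty,\]
such that each element of $D$ is an instance of some $u\in\U$ with excess at most $E$.
\end{proposition}
\begin{proof}
Let $\sigma$ be a shape with $p\le m$ variables, all of degree $k$. Let $C_\sigma$ be the set of $c$ for which $\sigma(c)$ is a $k$-frame. It is definable by Proposition~\ref{prop:uniform}(1). For $R\ge2\delta+\rho$, let $D(\sigma,R)$ be the set of elements of $D$ that are $R$-aligned instances of some $\sigma(c)$ with $c\in C_\sigma$. We prove the conclusion for every $D(\sigma,R)$, by downward induction on $p$. The case $p=0$ is the proposition.

Given $g\in D(\sigma,R)$, choose an $R$-aligned expression $g=u(z)$, with $u=\sigma(c)$ and $c\in C_\sigma$, for which $T=|c|$ is minimal. Its excess is at most some $E=E(\sigma,R)$. Apply Proposition~\ref{prop:cover} to $C_\sigma$, with $K=k$, at scale $t=\lceil T\rceil+2$. This gives $c=v(z')$ with $v\in\U_t$ and excess at most $N$.

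Insert the coordinates of $v$ in place of the coefficients of $\sigma$, and call the result $u'$. It has the \emph{old} variables of $\sigma$ and the \emph{new} variables of $v$. It is reduced because $u$ and $v$ are, and it is admissible for $D$ by Lemma~\ref{lem:fubini}. So each new variable has degree exactly $k$. Moreover $g$ is an instance of $u'$ with excess at most $E'=E+N$.

Fix $0<\eta<\frac1k-\frac1{k+1}$ and a large constant $T_0$.

\emph{Case 1: $T\le T_0$ or $|z'|\le\eta T$.} For given $t$, there are at most $t^Ne^{h(t+N)/(k+1)}$ choices of $v$, since $\|v\|\le t+N$. If $|z'|\le\eta T$, there are at most $t^{O(1)}e^{h\eta t}$ choices of $z'$. So $\sum e^{-h|c|/k}$ converges over all tuples $c$ arising in this case, and we put the frames $\sigma(c)$ in $\U$.

In the remaining cases $T>T_0$, and some new variable $y'$ has a value of length at least $\eta T/N$. Merge $u'$ into a frame as in Remark~\ref{rem:merge}. A block contains at most one old letter. Otherwise, substituting $z'$ would show that a letter of $u$ has a successor.

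\emph{Case 2: the block of $y'$ contains no old letter.} The merged frame has more than $p$ variables, and $g$ is an instance of it with excess at most $E'$. So $g$ lies in one of finitely many sets $D(\sigma',R')$, to which the induction hypothesis applies.

\emph{Case 3: the block of $y'$ contains an old letter $\lambda$.} We show that this contradicts the minimality of $T$. After inverting the block if necessary, every occurrence of $\lambda$ in $u'^{\pm1}$ is followed by the same word $w$, which contains no old letter and ends with $y'^{\pm1}$. The $k$ resulting copies of $w^{\pm1}$ in $u'$ are disjoint. Their value $b=w(z')$ satisfies $|b|\ge\eta T/N-E'$.

Choose $b'\in G$ with $b'o$ within $\rho$ of the midpoint of $[o,bo]$. Change variables in $u$ so that the value of $\lambda$ is multiplied on the right by $b'$. We obtain another expression for $g$ by a frame of shape $\sigma$. One break point moves for each copy of $w^{\pm1}$, from an end of that copy to a point within $\rho$ of its midpoint. The other break points stay fixed.

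By \eqref{eq:break}, the ends of each copy are within $E'+2\delta$ of the geodesic. If $T_0$ is large, the midpoint is therefore within $2\delta$ of it, and the moved break point is within $R$. Again by \eqref{eq:break}, the length of a moved break point exceeds that of every earlier break point by at least $|b|/2-O(1)$. It falls short of that of every later one by at least the same amount. So the new expression is $R$-aligned.

Finally, $T\ge\|v\|+k|z'|-N$, and the pieces that make up each copy of $w^{\pm1}$ have total length at least $|b|$. Hence the new coefficients have total length at most $T+N+k\rho-k|b|/2$. This is less than $T$ if $T_0$ is large.
\end{proof}

\begin{corollary}\label{cor:tight}
Under the same hypotheses, with $m\ge1$, put $\Lambda(L)=L^{m-1}e^{hL/k}$. Then $|D\cap B(L)|\lesssim\Lambda(L)$. For every $\varepsilon>0$ there are finitely many $k$-frames with exactly $m$ variables whose instances of excess at most $E$ include all but $(\varepsilon+o(1))\Lambda(L)$ elements of $D\cap B(L)$.
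\end{corollary}
\begin{proof}
By \eqref{eq:growth}, a frame $u$ with $p\ge1$ variables has $\lesssim L^{p-1}e^{h(L-\|u\|)/k}$ such instances in $B(L)$. Sum over $\U$. The frames without variables contribute $o(e^{hL/k})$, by summability.
\end{proof}

\section{Element count: Lower bounds}\label{sec:lower}

For a frame $u$, let $W_u\subset G[y]$ be the finite set of subwords of the $u_j^{\pm1}$ that run between two break points, including the empty word. Say that a substitution \emph{separates} $W_u$ if it is injective on $W_u$. Let $Z_u$ be the set of $z$ that separate $W_u$ and satisfy $u(z)\in D$. It is definable, and it is generic by Corollary~\ref{cor:thin}. For $k$-frames $u$ and $u'$ with $p$ variables each, consider the definable set
\[\Delta_{u,u'}=\{(z,z')\in Z_u\times Z_{u'}:u(z)=u'(z')\}.\]

\begin{lemma}\label{lem:coinc}
Every variable in an admissible pattern for $\Delta_{u,u'}$ has degree at least $2$. In a $2$-frame $(v,v')$ for $\Delta_{u,u'}$, each variable occurs once in $v$ and once in $v'$, and each coordinate contains at most one letter.

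Hence a $2$-frame has at most $p$ variables. If it has exactly $p$, there is a change of variables $\gamma$ with $u=u'\gamma$ such that all its instances satisfy $z'=\gamma z$.
\end{lemma}
\begin{proof}
Let $(v,v')$ be admissible, and write $G[x]$ for the group containing it. By Corollary~\ref{cor:thin}, $u(v)=u'(v')$ in $G[x]$. Also $v$ separates $W_u$ and $v'$ separates $W_{u'}$, because some instance does.

\emph{Step 1: cancellation.} Let $x$ be a variable that occurs once or twice in $v$. Write out $u(v)^{\pm1}$ and reduce. Two copies of $x^{\pm1}$ that cancel enclose a trivial subword. They come from different occurrences of letters in $u^{\pm1}$, because $v$ is reduced.

They also come from different occurrences of $x^{\pm1}$ in $v$. Otherwise they would lie in the first and last letters of a subword $\lambda w\lambda^{-1}$ with $w(v)=1$. Separation would give $w=1$, although $u$ is reduced. In particular, if $x$ occurs once in $v$, then none of its copies cancel.

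Suppose that $x$ occurs twice in $v$ and all its copies cancel. Display the two occurrences as $\lambda(v)=axb$ and $\lambda'(v)=a'x^{-1}b'$. Every occurrence of $\lambda$ in $u^{\pm1}$ then has a partner. It either begins a subword $\lambda w_1\lambda'$ with $w_1(v)=b^{-1}a'^{-1}$, or ends a subword $\lambda'w_2\lambda$ with $w_2(v)=b'^{-1}a^{-1}$.

These possibilities cannot both occur. If they did, $\lambda w_1$ and $(\lambda'w_2)^{-1}$ would both take the value $axa'^{-1}$, so they would be equal. Then $\lambda w_1$ would end in $\lambda'^{-1}$, and $\lambda w_1\lambda'$ would not be reduced. So all partners lie on the same side, and by separation they are reached through the same word. Thus $\lambda$ or $\lambda^{-1}$ has a successor in $u$, a contradiction.

We conclude that a variable occurring once or twice in $v$ occurs in the reduced form of $u(v)$, and hence occurs in $v'$. By symmetry, a variable of degree at most $2$ occurs exactly once in each of $v$ and $v'$.

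\emph{Step 2: frames.} Let $(v,v')$ be a $2$-frame. By Step 1, no letters cancel in $u(v)$ or in $u'(v')$. Suppose that a coordinate of $v$ contains consecutive letters $\chi$ and $\chi'$, with coefficient $b$ between them. Then $\chi$ is always followed by $b\chi'$ in $u(v)^{\pm1}=u'(v')^{\pm1}$.

Let $\lambda$ be the letter of $u'^{\pm1}$ for which $\lambda(v')$ contains $\chi$. If $\chi$ is not the last letter of $\lambda(v')$, then $\chi$ has a successor in $(v,v')$, which is impossible. If it is the last, then every occurrence of $\lambda$ begins a subword $\lambda w\lambda'$, where $w(v')\in G$ and $\chi'$ is the first letter of $\lambda'(v')$. The letter $\lambda'$ is unique, and $b$ determines $w(v')$. By separation $w$ is unique too. So $\lambda$ has a successor in $u'$, again a contradiction. The same argument applies with $v$ and $v'$ exchanged.

If there are $p$ variables, then $v$ and $v'$ are themselves changes of variables, and we take $\gamma=v'v^{-1}$.
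\end{proof}

\begin{proposition}\label{prop:lower}
If $D$ has a $k$-frame $u$ with $p\ge1$ variables, then $|D\cap B(L)|\gtrsim L^{p-1}e^{hL/k}$.
\end{proposition}
\begin{proof}
Put $Z=Z_u\cap B(T)$, so that $|Z|\asymp T^{p-1}e^{hT}$. By Lemma~\ref{lem:coinc}, Corollary~\ref{cor:tight} applies to $\Delta_{u,u}$ with the values $2$ and $p$. It gives $|\Delta_{u,u}\cap B(2T)|\lesssim T^{p-1}e^{hT}$. By Cauchy--Schwarz,
\[|u(Z)|\ge\frac{|Z|^2}{|\Delta_{u,u}\cap B(2T)|}\gtrsim T^{p-1}e^{hT}.\]
Finally, $u(Z)\subset D\cap B(kT+\|u\|)$.
\end{proof}

Suppose now that $k<\infty$ for $D$. Take an admissible pattern with a variable of degree $k$, and give its other variables generic values. By Lemma~\ref{lem:fubini} and Corollary~\ref{cor:thin}, the result is reduced and admissible. Having one variable, it is a frame by Remark~\ref{rem:merge}. So $m\ge1$. Comparing Proposition~\ref{prop:lower} with \eqref{eq:weak} shows that $m<\infty$. Corollary~\ref{cor:tight} now applies to $D$, and
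\begin{equation}\label{eq:order}
|D\cap B(L)|\asymp\Lambda(L)=L^{m-1}e^{hL/k}.
\end{equation}

\section{Element count: Asymptotics}\label{sec:asym}

\subsection{Local functions}
Let $Y_R$ be the closed $R$-ball about $o$ in $Y$. For $g\in G$, define a function on $Y_R\times Y_R$ by
\[M_R(g)(p,q)=d(p,gq)-|g|.\]
These functions form a precompact set in the uniform norm. Call a function on $G^m$ \emph{local} if, for some $R$, it is a uniformly continuous function of $(M_R(z_1),\dots,M_R(z_m))$. For example, $|\gamma z|-|z|$ is local for each $\gamma\in\Gamma$.

\begin{lemma}\label{lem:local}
Let $u\in\F$ and $E\ge0$. There is a local function $\beta$, integer-valued in case \textup{(W)}, with the following property. If all $|z_i|$ are sufficiently large, and either $\ex(u,z)\le E$ or $\|u\|-\beta(z)\le E$, then
\[|u(z)|=k|z|+\beta(z).\]
\end{lemma}
\begin{proof}
Consider the broken geodesics obtained by moving the interior break points of $u(z)$ by at most $R$ in $Y$. Write their least total length as $k|z|+\beta_R(z)$. Then $\beta_R$ is local. If $\ex(u,z)\le E_1$ and $R$ is large in terms of $E_1$, then by \eqref{eq:break} the true geodesics are among these paths, and the formula holds.

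It remains to show that $\|u\|-\beta_R(z)\le E$ implies $\ex(u,z)\le E_1$, for some $E_1\ge E$ independent of large $R$. Consider a corner $\lambda c\lambda'$ of $u$. Suppose that the Gromov product at $o$ of $\lambda(z)^{-1}o$ and $c\lambda'(z)o$ exceeds an integer $t\le R-\|u\|$. Move both break points of the corner to the point at distance $t$ along $[o,\lambda(z)^{-1}o]$. This saves at least $2t-O(\delta)$ in length, so $2t\le E+O(\delta)$.

Thus the Gromov products at all corners are bounded independently of $R$. In a hyperbolic space, a chain of sufficiently long segments with bounded consecutive Gromov products loses only a bounded amount of length at each corner \cite{CDP}. This gives $E_1$.
\end{proof}

In case (C), suppose that $go\to\xi^+$ and $g^{-1}o\to\xi^-$. Then $M_R(g)$ converges uniformly to the sum of the Busemann functions at $\xi^+$ and $\xi^-$. So local functions have continuous boundary values on $(\partial X)^{2m}$.

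Since $u$ is reduced and $\nu$ has no atoms, the two directions at each corner of $u$ are distinct for almost every $\xi$. The excess is then bounded as $z$ approaches $\xi$, and Lemma~\ref{lem:local} shows that $b_u(\xi)$ exists and is finite.

Let $\gamma\in\Gamma$, and let $s(\xi)$ be the boundary value of $|\gamma z|-|z|$. Then $b_{u\gamma^{-1}}(\gamma\xi)=b_u(\xi)-ks(\xi)$, and by conformality $\gamma$ has Jacobian $e^{-hs}$ with respect to $\nu^{\otimes2m}$. So $\Gamma$ preserves $\mu$. It acts freely almost everywhere, because $\nu$ has no atoms and each non-trivial element of $G$ fixes only two boundary points.

\begin{lemma}\label{lem:equi}
Let $f$ and $\beta$ be local, with $\beta$ integer-valued in case \textup{(W)}, and put
\[A(L)=\Lambda(L)^{-1}\sum_{z\in G^m,\ k|z|+\beta(z)\le L}f(z).\]
In case \textup{(C)}, $A(L)$ converges to $\kappa\int fe^{-h\beta/k}\,d\nu^{\otimes2m}$, where $\kappa^{-1}=hk^{m-1}(m-1)!$. In case \textup{(W)}, $A(L)$ differs by $o(1)$ from a periodic function, which has period $k$ for a free basis.
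\end{lemma}
\begin{proof}
In case (C), partition $\overline X\times\overline X$ into small sets with $\nu\otimes\nu$-null boundary. By \eqref{eq:roblin}, a set of measure $a$ contains $(a/h+o(1))e^{ht}$ orbit pairs with $|g|\le t$. Convolving, a product of such sets contains
\[\Big(\frac{a_1\cdots a_m}{h\,(m-1)!}+o(1)\Big)t^{m-1}e^{ht}\]
tuples with $|z|\le t$. On each product, $f$ and $\beta$ are almost constant once all $|z_i|$ are large. Put $t=(L-\beta)/k$ and refine the partition.

In case (W), $M_R$ takes finitely many values. The shortlex geodesics form a biautomatic structure \cite{ECH}. So for $p,q\in G$ and $j\in\mathbb Z$, the normal forms of the elements $g$ with $|p^{-1}gq|-|g|=j$ form a regular language. Each level set of $M_R$ is therefore regular. It has $O(e^{ht})$ words of length $t$, so by Perron--Frobenius theory it has $(a(t)+o(1))e^{ht}$ of them, with $a$ periodic. For a free basis, $M_R(g)$ depends only on the first and last $R$ letters of a long word $g$, and $a$ is constant.

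Convolving gives $(a'(t)+o(1))t^{m-1}e^{ht}$ tuples with $|z|=t$ and prescribed values of $M_R$, where $a'$ is periodic. Now sum over $t\le(L-\beta)/k$.
\end{proof}

\subsection{Proof of Theorem~\ref{A}}
Fix a continuous non-increasing function $\psi$ that equals $1$ on $(-\infty,0]$ and $0$ on $[1,\infty)$. For $u\in\F$, put $\psi_j(u,z)=\psi(\ex(u,z)-j)$ if $\|u\|\le j$, and $\psi_j(u,z)=0$ otherwise. Only finitely many frames have non-zero weight. Let $n_j(g)$ be the sum of $\psi_j(u,z)$ over all $u\in\F$ and $z\in Z_u$ with $u(z)=g$. Then
\begin{equation}\label{eq:mult}
\sum_{g\in B(L)}\min(1,n_j(g))=\sum_{u\in\F}\ \sum_{z\in Z_u,\ |u(z)|\le L}\frac{\psi_j(u,z)}{\max(1,n_j(u(z)))}.
\end{equation}
In every non-zero term, $|z|\le T=(L+j+1)/k$. So a thin set of $z$ contributes $o(\Lambda(L))$.

Let $\varepsilon>0$. By Corollary~\ref{cor:tight}, for all large $j$ the left side of \eqref{eq:mult} differs from $|D\cap B(L)|$ by at most $(\varepsilon+o(1))\Lambda(L)$. Fix such a $j$.

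Next apply Corollary~\ref{cor:tight} and Lemma~\ref{lem:coinc} to the finitely many sets $\Delta_{u,u'}$ with $\|u\|,\|u'\|\le j$. For every sufficiently large finite set $\Gamma_0\subset\Gamma$, all but $(\varepsilon+o(1))\Lambda(L)$ of their elements in $B(2T)$ satisfy $(u',z')=(u\gamma^{-1},\gamma z)$ for some $\gamma\in\Gamma_0$. For $z$ outside a thin set, these pairs are distinct for distinct $\gamma\in\Gamma_0$, and $\gamma z\in Z_{u\gamma^{-1}}$. So the right side of \eqref{eq:mult} differs by at most $(\varepsilon+o(1))\Lambda(L)$ from
\begin{equation}\label{eq:final}
\sum_{\|u\|\le j}\ \sum_{z\in G^m,\ |u(z)|\le L}\frac{\psi_j(u,z)}{\max\big(1,\sum_{\gamma\in\Gamma_0}\psi_j(u\gamma^{-1},\gamma z)\big)}.
\end{equation}

Apply Lemma~\ref{lem:local} with $E=j+1$, and note that
\[\ex(u\gamma^{-1},\gamma z)=\ex(u,z)+\|u\gamma^{-1}\|-\|u\|+k(|\gamma z|-|z|).\]
Outside a thin set, the summand in \eqref{eq:final} is thus a local function of $z$, and on its support $|u(z)|=k|z|+\beta(z)$. Lemma~\ref{lem:equi} applies.

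In case (W), we have shown that $|D\cap B(L)|/\Lambda(L)$ is eventually within $3\varepsilon$ of a periodic function. Two periodic functions that are eventually close are close everywhere. So these functions converge uniformly as $\varepsilon\to0$, and their limit is $c$. It is bounded away from zero by \eqref{eq:order}.

In case (C), the same argument shows that $|D\cap B(L)|/\Lambda(L)$ has a finite positive limit $c$. To identify it, extend $\psi_j$ to $\F\times(\partial X)^{2m}$, using $\|u\|-b_u$ as the excess. The sum \eqref{eq:final}, divided by $\Lambda(L)$, tends to
\[\kappa\int\frac{\psi_j}{\max(1,\sum_{\gamma\in\Gamma_0}\psi_j\circ\gamma)}\,d\mu.\]
Similarly, $\int\psi_j\sum_{\Gamma_0}\psi_j\circ\gamma\,d\mu$ is a normalized limit of weighted counts of elements of the sets $\Delta_{u,u'}\cap B(2T)$. By Corollary~\ref{cor:tight}, it is bounded independently of $\Gamma_0$. So almost every orbit meets $\{\psi_j=1\}$ in finitely many points. These sets exhaust the space up to a null set, and hence the action has a measurable fundamental domain $\Omega$.

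As $\Gamma_0$ exhausts $\Gamma$, the displayed expression tends to
\[\kappa\int_\Omega\min\Big(1,\sum_{\gamma\in\Gamma}\psi_j\circ\gamma\Big)\,d\mu.\]
As $j\to\infty$, this increases to $\kappa\mu(\Omega)$. Therefore $c=\kappa\vol(D)$.\qed

\begin{proof}[Proof of Corollary~\ref{D}]
Since $G$ contains non-abelian free groups, $w$ takes a value $a\ne1$. The pattern $yay^{-1}$ is admissible, so $k\le2$. If $k=1$, there is a frame with a single letter, so the set of values is generic. Lemma~\ref{lem:formal} then gives $y=w(\phi)$ for some tuple $\phi$ in $G[y]$, and every element is a value. Otherwise $k=2$, and Theorem~\ref{A} applies.
\end{proof}

\section{Conjugacy class count}\label{sec:conj}

In this section $D\subset G$ is definable and invariant under conjugation, and $k$ and $m$ are its cyclic invariants. We use the following standard facts \cite{CDP,CK}. Roots in $G$ are unique, and centralizers of non-trivial elements are cyclic. The stable translation length $\tau$ is bounded below on $G\setminus\{1\}$, and $\tau\le l\le\tau+O(1)$. If $l(g)$ is large, there is a $g$-invariant uniform quasigeodesic $A_g\subset Y$ on which $d(p,gp)=l(g)$, and
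\begin{equation}\label{eq:axis}
d(p,gp)\ge l(g)+2d(p,A_g)-O(1)\qquad(p\in Y).
\end{equation}
The excess of an instance of a cyclic pattern is defined using $l(u(z))$ in place of $|u(z)|$.

Every class in $D$ meets the set
\[D^*=\{g\in D:|g|\le l(g)+2\rho\}.\]
Suppose that $g=u(z)\in D^*$, where $u$ is a pattern that is not cyclically reduced. Its first and last letters cancel after conjugation, so the value $z_i$ of their variable satisfies
\begin{equation}\label{eq:cyc}
2|z_i|\le\ex(u,z)+2\rho.
\end{equation}
Hence the patterns that Proposition~\ref{prop:cover}, with $R=2\rho$, provides for elements of $D^*$ are cyclically reduced. As before, $|\mathcal C_D(L)|\le e^{o(L)}$ if $k=\infty$, and $|\mathcal C_D(L)|\le L^{O(1)}e^{hL/k}$ otherwise. Assume from now on that $k<\infty$.

\subsection{Lower bounds}
For a cyclic frame $u$, let $W_u$ consist of the subwords of $u^{\pm3}$, and define $Z_u$ as before. Define $\Delta_{u,u'}$ by requiring $u(z)$ and $u'(z')$ to be conjugate. If $(v,v')$ is admissible for this set, then $u(v)$ and $u'(v')$ are conjugate in $G[x]$ by Lemma~\ref{lem:formal}. So their cyclically reduced forms agree.

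The proof of Lemma~\ref{lem:coinc} uses only that cancelling letters enclose a trivial subword, and that no letter of $u$ or $u'$ has a successor. It therefore applies with all words read cyclically. As in Proposition~\ref{prop:lower}, a cyclic $k$-frame with $p$ variables gives $|\mathcal C_D(L)|\gtrsim L^{p-1}e^{hL/k}$. In particular, $m<\infty$.

\subsection{Upper bounds}

\begin{proposition}\label{prop:cyctight}
We have $|\mathcal C_D(L)|\lesssim\Lambda(L)=L^{m-1}e^{hL/k}$. For each $\varepsilon>0$, all but $(\varepsilon+o(1))\Lambda(L)$ of these classes are as follows. If $m\ge1$, they are instances with bounded excess of finitely many cyclic $k$-frames with $m$ variables. If $m=0$, they are $k$-th powers.
\end{proposition}
\begin{proof}
\emph{Step 1: linear and cyclic frames.} Let $u$ be a cyclically reduced $k$-frame in the linear sense, with $p\ge1$ variables. If no letter has a successor cyclically, then $p\le m$. Suppose instead that $\lambda$ is always followed cyclically by $c\lambda'$. If $\lambda'=\lambda$, then $u$ is conjugate to $(\lambda c)^k$ and $p=1$. Otherwise we can merge $\lambda c\lambda'$ into one letter.

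Every cyclic successor relation in $u$ must involve the corner where the two ends of $u$ meet. The merge absorbs this corner, so it produces a cyclic frame with $p-1$ variables. Thus $p\le m+1$ in all cases. If $p=m+1$, then either $m=0$ and $u$ is a $k$-th power, or $m\ge1$ and $u$ merges to a cyclic frame with $m$ variables.

\emph{Step 2: covering $D^*$.} Repeat the proof of Proposition~\ref{prop:sum} for the elements of $D^*$, allowing only cyclically reduced frames in $C_\sigma$. By Step 1, these have at most $m+1$ variables. When applying Proposition~\ref{prop:cover} to $C_\sigma$, take its parameter $R$ to be $E+2\rho$.

We need one extra check: that $u'$ is cyclically reduced. A pair of old letters cannot cancel cyclically, because $u$ is cyclically reduced. A pair of new letters cannot cancel, by \eqref{eq:cyc} and Proposition~\ref{prop:cover}(3). So the new variables again have degree exactly $k$. Merging and changes of variables preserve cyclic reducedness, and the rest of the proof is unchanged. Hence Corollary~\ref{cor:tight} holds for $D^*$, with cyclically reduced frames and with $m+1$ in place of $m$.

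\emph{Step 3: dividing by $L$.} Discard the classes of length less than $L/(k+1)$, and those that are $j$-th powers for some $j>k$. There are $O(Le^{hL/(k+1)})$ of them. For any other class $[g]\in\mathcal C_D(L)$, each non-trivial element of the centralizer of $g$ moves every point by at least $\tau(g)/k$.

Choose $\gtrsim L$ distinct elements $a\in G$ with $ao$ within $\rho$ of $A_g$ and with mutual distances less than $\tau(g)/k$. The conjugates $a^{-1}ga$ are distinct and lie in $D^*\cap B(L+2\rho)$. So the bounds of Step 2 can be divided by $L$. Step 1 then gives the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}
Suppose first that $m\ge1$. The two previous subsections give the order of growth.

Lemma~\ref{lem:local} holds for cyclic frames, with $l(u(z))$ in place of $|u(z)|$. To see this, define $\beta_R$ using $u(z)$-periodic broken geodesics, in which all break points may move. If the excess is bounded, then by \eqref{eq:axis} a point of $A_{u(z)}$ lies a bounded distance from the first break point. A geodesic from that point to its image is one of the competing paths when $R$ is large. Conversely, bounded Gromov products at all corners of the periodic chain bound $\|u\|+k|z|-\tau(u(z))$.

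The proof of Theorem~\ref{A} now applies to conjugacy classes. Proposition~\ref{prop:cyctight} replaces Corollary~\ref{cor:tight} for $D$, and the cyclic version of Lemma~\ref{lem:coinc} controls the multiplicities.

Suppose finally that $m=0$. Specializing variables as in Section~\ref{sec:lower} gives an admissible cyclic pattern with one variable, of degree $k$. It is not a frame, so it equals $(\lambda c)^k$. Hence $y^k$ is admissible. By Proposition~\ref{prop:01} and Corollary~\ref{cor:thin}, at most $T^{O(1)}e^{hT/2}$ classes $[g]$ of length at most $T$ have $g^k\notin D$. Together with Proposition~\ref{prop:cyctight} and uniqueness of roots, this gives
\[|\mathcal C_D(L)|=|\{[g]:l(g^k)\le L\}|+o(e^{hL/k}/L).\]
The first term on the right is $\asymp e^{hL/k}/L$ by \cite{CK}. In case (C) it is asymptotic to $k\,e^{hL/k}/hL$ by the prime geodesic theorem \cite[Chapitre 5]{Rob}.\qed

\begin{proof}[Proof of Corollary~\ref{C}]
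Let $D'\subset D$ be the definable subset with the given property. By Theorem~\ref{A} or~\ref{B}, either $D'$ has a smaller order of growth than $D$, or it has the same $k$ and $m$. The probability tends to zero in the first case, and to the ratio of the leading constants in the second.
\end{proof}

\begin{thebibliography}{ECH+92}
\bibitem[BV02]{BV} R. Bacher and A. Vdovina, \emph{Counting 1-vertex triangulations of oriented surfaces}, Discrete Math. 246 (2002).
\bibitem[BM90]{BM} V. Batyrev and Yu. Manin, \emph{Sur le nombre des points rationnels de hauteur born\'e des vari\'et\'es alg\'ebriques}, Math. Ann. 286 (1990).
\bibitem[CCN26]{CCN} R. Chakraborty, I. Choi and B. Nag, \emph{Counting elements and conjugacy classes of fixed genus in hyperbolic groups}, arXiv:2611.25330.
\bibitem[CE21]{CE} L. Ciobanu and M. Elder, \emph{The complexity of solution sets to equations in hyperbolic groups}, Israel J. Math. 245 (2021).
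\bibitem[Coo93]{Coo} M. Coornaert, \emph{Mesures de Patterson--Sullivan sur le bord d'un espace hyperbolique au sens de Gromov}, Pacific J. Math. 159 (1993).
\bibitem[CDP90]{CDP} M. Coornaert, T. Delzant and A. Papadopoulos, \emph{G\'eom\'etrie et th\'eorie des groupes}, Lecture Notes in Math. 1441, Springer, 1990.
\bibitem[CK02]{CK} M. Coornaert and G. Knieper, \emph{Growth of conjugacy classes in Gromov hyperbolic groups}, Geom. Funct. Anal. 12 (2002).
\bibitem[ECH+92]{ECH} D. Epstein, J. Cannon, D. Holt, S. Levy, M. Paterson and W. Thurston, \emph{Word processing in groups}, Jones and Bartlett, 1992.
\bibitem[ES23]{ES} V. Erlandsson and J. Souto, \emph{Counting geodesics of given commutator length}, Forum Math. Sigma 11 (2023).
\bibitem[Gab97]{Gab} D. Gaboriau, \emph{G\'en\'erateurs ind\'ependants pour les syst\`emes d'isom\'etries de dimension un}, Ann. Inst. Fourier 47 (1997).
\bibitem[KS88]{KS} A. Katsuda and T. Sunada, \emph{Homology and closed geodesics in a compact Riemann surface}, Amer. J. Math. 110 (1988).
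\bibitem[KM13]{KM} O. Kharlampovich and A. Myasnikov, \emph{Definable sets in a hyperbolic group}, Internat. J. Algebra Comput. 23 (2013).
\bibitem[Mak82]{Mak} G. Makanin, \emph{Equations in a free group}, Izv. Akad. Nauk SSSR Ser. Mat. 46 (1982).
\bibitem[Mar04]{Mar} G. Margulis, \emph{On some aspects of the theory of Anosov systems}, Springer, 2004.
\bibitem[Mer66]{Mer} Yu. Merzlyakov, \emph{Positive formulae on free groups}, Algebra i Logika 5 (1966).
\bibitem[Pey95]{Pey} E. Peyre, \emph{Hauteurs et mesures de Tamagawa sur les vari\'et\'es de Fano}, Duke Math. J. 79 (1995).
\bibitem[PS87]{PS} R. Phillips and P. Sarnak, \emph{Geodesics in homology classes}, Duke Math. J. 55 (1987).
\bibitem[PR98]{PR} W. Plandowski and W. Rytter, \emph{Application of Lempel--Ziv encodings to the solution of word equations}, ICALP 1998, Lecture Notes in Comput. Sci. 1443.
\bibitem[RS95]{RS} E. Rips and Z. Sela, \emph{Canonical representatives and equations in hyperbolic groups}, Invent. Math. 120 (1995).
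\bibitem[Rob03]{Rob} T. Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. 95 (2003).
\bibitem[Sel09]{Se7} Z. Sela, \emph{Diophantine geometry over groups VII: The elementary theory of a hyperbolic group}, Proc. Lond. Math. Soc. 99 (2009).
\bibitem[Sel13]{Se8} Z. Sela, \emph{Diophantine geometry over groups VIII: Stability}, Ann. of Math. 177 (2013).
\end{thebibliography}
\end{document}
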